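\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\Lop{\mathcal L}
\def\E{\mathcal E}
\def\J{\mathcal J}
\def\HH{\mathcal H}
\def\tp{^{\mathsf T}}
\def\tr{\operatorname{tr}}
\def\diag{\operatorname{diag}}
\def\dd{\mathrm d}

\begin{document}

\title{Stationary state and relaxation of a stochastic model of anomalous heat transport: rigorous results for fixed and free ends}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a chain of $N$ harmonic oscillators that exchange momenta at random and are driven by two Langevin baths. Each end may be fixed or free, and the bath couplings are arbitrary. We prove that the stationary heat current is asymptotic to a constant times $N^{-1/2}$. The constant is given by a variational formula in which the boundaries enter only through two reflection coefficients. We also prove that, starting from local equilibrium, the covariance matrix follows a fractional diffusion equation. The error vanishes uniformly in the matrix indices and in time, up to and including the stationary state. When at least one end is free, we obtain the exact asymptotics of the spectral gap of the covariance dynamics, which is of order $N^{-3/2}$. Earlier rigorous results for the open chain concerned free ends, spatial averages and finite macroscopic times. The proofs rest on an exact mapping onto a resistor network with long-range conductances.
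\end{abstract}

\section{Introduction}

A harmonic chain placed between two heat baths carries a current that does not decay with its length $N$ \cite{RLL}, whereas Fourier's law would require a decay as $1/N$. One-dimensional systems that conserve momentum generally fall between these two behaviours. Their stationary current decays as a smaller power of $N$, and their temperature profile remains nonlinear in the thermodynamic limit \cite{LLP}.

The simplest model of this kind is a harmonic chain with a noise that conserves energy and momentum. Basile, Bernardin and Olla proved that its Green--Kubo integral diverges \cite{BBO}. In the infinite system, energy spreads according to a heat equation with the fractional Laplacian $|\Delta|^{3/4}$ \cite{JKO}; see also \cite{BGJ}.

The open chain was analysed by Lepri, Mej\'ia-Monasterio and Politi through a scaling Ansatz for the covariances. For fixed boundary conditions (BC) they obtained the stationary profile and current \cite{LMP09}, and then an evolution equation for the temperature, whose eigenvalues were found numerically to grow with the power $3/2$ \cite{LMP10}. Boundary layers \cite{DLLMP} prevented them from treating free BC. Kundu et al.\ later identified the operator of \cite{LMP10} in a cosine basis and studied its spectrum \cite{KBSKD}. For free BC, following a L\'evy-flight picture \cite{LP}, Cividini et al.\ used fluctuating hydrodynamics to predict an integral equation for the stationary profile, with a phenomenological prefactor \cite{CKMM}. None of these derivations is rigorous.

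The closest rigorous work is due to Komorowski and Olla \cite{KO1,KO2}. For two free ends, they treat the weak convergence of the mean energy profile at each finite time on the scale $N^{3/2}$, and they bound the time-integrated current from above. They also remark that their method applies to fixed ends. Such results take $N\to\infty$ before $t\to\infty$, so they do not describe the stationary state of the chain. To our knowledge, even the order of magnitude $N^{-1/2}$ of the stationary current had not been proved.

In this paper we prove the convergence of the stationary current and profile for fixed, free and mixed BC. We show that the hydrodynamic description holds site by site and uniformly over all times, so that the two limits commute. We also find the slowest relaxation rate of the whole covariance matrix when an end is free. Our starting point is that, for second moments, each bond acts as a self-consistent reservoir. Such reservoirs go back to \cite{BRV,BLL}. For velocity-flip noise, the analogous equivalence was used in \cite{DVL}, and a related renewal equation in \cite{Luk}. Here it leads to a network whose conductances are positive and explicit, so that the limit can be taken in a variational principle without expanding the boundary layers.

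Section \ref{sec:model} defines the model and the limiting objects, and section \ref{sec:results} states the results. The network is derived in section \ref{sec:dyn}. In section \ref{sec:bc} we compute the effect of the boundaries and obtain the stationary state. Relaxation is treated in section \ref{sec:relax}, and section \ref{sec:concl} contains some final comments. The technical estimates are proved in the appendices.

\section{Stochastic model}\label{sec:model}

The Hamiltonian is
\[
H=\frac12\sum_{i=1}^Np_i^2+\frac{\omega^2}2\Big[\sum_{i=1}^{N-1}(q_{i+1}-q_i)^2+k_+q_1^2+k_-q_N^2\Big],
\]
and the equations of motion are
\[
\dot q_i=p_i,\qquad \dot p_i=-\partial H/\partial q_i+\delta_{i,1}(\xi_+-\lambda_+p_1)+\delta_{i,N}(\xi_--\lambda_-p_N).
\]
Here $\lambda_\pm>0$, and $\xi_\pm$ are independent white noises of intensity $2\lambda_\pm T_\pm$. In addition, each pair of neighbours exchanges its momenta at rate $\gamma>0$. An end is \emph{free} if $k_\pm=0$ and \emph{fixed} if $k_\pm>0$; the fixed BC of \cite{LMP10} correspond to $k_\pm=1$. We set $\omega=1$. The general case follows by replacing $t,\gamma,\lambda_\pm$ with $\omega t,\gamma/\omega,\lambda_\pm/\omega$.

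Throughout, $N$ is large. The symbol $\lesssim$ denotes an inequality up to a constant independent of $N$, of time and of the lattice indices, and $c$ denotes a positive constant of the same kind. We write $\|\cdot\|$ for the operator norm and $|\cdot|_\infty$ for the largest modulus of an entry. Symmetric matrices are ordered as quadratic forms.

\subsection{Covariance matrix}

Let $r_x=q_{x+1}-q_x$ for $1\le x\le N-1$. At a fixed end we add the coordinate $r_0=\sqrt{k_+}\,q_1$ or $r_N=-\sqrt{k_-}\,q_N$. We write $r=Bq$ and $X=(r,p)$, so that $H=|X|^2/2$.

The vector $X$ belongs to $\HH=\operatorname{Ran}B\oplus\mathbb R^N$. Let $\Pi$ be the orthogonal projector onto $\HH$. It is the identity unless both ends are fixed. In that case there is one constraint,
\begin{equation}\label{constraint}
r_0/\sqrt{k_+}+r_1+\dots+r_{N-1}+r_N/\sqrt{k_-}=0,
\end{equation}
and $|\Pi-I|_\infty\lesssim1/N$. Covariances and their differences are symmetric matrices with $D=\Pi D\Pi$, and all maps on matrices below act on this space.

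Denoting by $e_i$ the unit vector along $p_i$, we define
\[
b_0=\sqrt{\lambda_+}\,e_1,\qquad b_x=\sqrt\gamma\,(e_{x+1}-e_x)\quad(1\le x\le N-1),\qquad b_N=\sqrt{\lambda_-}\,e_N.
\]
We call the indices $1,\dots,N-1$ \emph{bonds} and the indices $0,N$ \emph{baths}. The mean of $X$ evolves with the matrix
\[
A=\begin{pmatrix}0&B\\-B\tp&-W\end{pmatrix},\qquad W=\sum_{x=0}^Nb_xb_x\tp .
\]
It is banded and bounded uniformly in $N$. Moreover $A\tp=\Theta A\Theta$, where $\Theta(r,p)=(-r,p)$. Since $W$ is positive definite on the momenta, an eigenvector with an imaginary eigenvalue has $p=0$ and $B\tp r=0$. Hence $e^{tA}\to0$ on $\HH$.

A collision on the bond $x$ maps $X$ to $X-(b_x\cdot X)b_x/\gamma$. The matrix $C=\langle XX\tp\rangle$ therefore obeys the closed equation
\begin{equation}\label{cov}
\dot C=AC+CA\tp+2\sum_{x=0}^N\theta_xb_xb_x\tp ,
\end{equation}
where
\begin{equation}\label{theta}
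\theta_0=T_+,\qquad\theta_N=T_-,\qquad\theta_x=\frac{b_x\cdot Cb_x}{2\gamma}=\frac12\langle(p_{x+1}-p_x)^2\rangle\quad\text{on the bonds}.
\end{equation}

For $T_\pm=0$ we write \eqref{cov} as $\dot C=\Lop C$, and we set $S_t=e^{t\Lop}$. This semigroup evolves second moments, so it preserves positivity. Since $\Lop\Pi=-2b_0b_0\tp-2b_Nb_N\tp\le0$, we have $S_t\Pi\le\Pi$, and hence
\begin{equation}\label{contr}
\|S_tD\|\le\|D\|.
\end{equation}

\subsection{Continuum limit}\label{sec:cont}

To each coordinate $X_\alpha$ we assign a position $u_\alpha\in[0,1]$, equal to $i/N$ for $p_i$ and to $x/N$ for $r_x$. For a continuous function $f$, let $\diag f$ be the diagonal matrix with entries $f(u_\alpha)$. We say that a sequence $D_N$ has the \emph{profile} $f$, and write $D_N\simeq f$, if
\[
\sup_N\|D_N\|<\infty\qquad\text{and}\qquad|D_N-\diag f|_\infty\to0 .
\]
An example is the local equilibrium covariance $\Pi(\diag f)\Pi$. For vectors, $\theta^N\to f$ means $\max_x|\theta^N_x-f(x/N)|\to0$. The macroscopic unit of time is
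\[
\tau_N=\sqrt\gamma\,N^{3/2}.
\]

The BC will enter only through the reflection coefficients
\begin{equation}\label{R}
R_\pm=1\quad\text{at a fixed end},\qquad R_\pm=\Big(\frac{1-\lambda_\pm}{1+\lambda_\pm}\Big)^2\quad\text{at a free end}.
\end{equation}
Set $m^\pm_\mu(u)=\mu(1+R_\pm e^{-2\mu u})$ for $u>0$, and $m^\pm_\mu(0)=1-R_\pm$. For $0\le u<v\le1$ define
\begin{equation}\label{g}
g(u,v)=\frac1{4\pi}\int_0^\infty\frac{e^{-\mu(v-u)}\,m^+_\mu(u)\,m^-_\mu(1-v)}{1-R_+R_-e^{-2\mu}}\,\frac{\dd\mu}{\sqrt\mu}.
\end{equation}
Let $\nu$ be the Lebesgue measure on $[0,1]$ plus unit masses at $0$ and $1$, and put
\begin{equation}\label{E}
\E(f)=\iint_{u<v}g(u,v)\,[f(u)-f(v)]^2\,\nu(\dd u)\nu(\dd v).
\end{equation}

We denote by $\mathcal C_0$ the continuous functions that vanish at $0$ and $1$, and set $V=H^{3/4}(0,1)\cap\mathcal C_0$. We use three standard facts \cite{Gri}: $H^{3/4}(0,1)$ embeds compactly in the continuous functions; smooth functions of compact support are dense in $V$; and Hardy's inequality $\int f^2[u(1-u)]^{-3/2}\dd u\lesssim\|f\|^2_{H^{3/4}}$ holds on $V$.

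By \eqref{g}, $g(u,v)$ is bounded above and below by multiples of $(v-u)^{-5/2}$ when $0<u<v<1$. Also, $g(0,v)\lesssim v^{-3/2}$, $g(u,1)\lesssim(1-u)^{-3/2}$ and $g(0,1)<\infty$. Thus $\E$ is continuous on $H^{3/4}$, and $\E^{1/2}$ is an equivalent norm on $V$.

Let $\Lambda$ be the self-adjoint operator in $L^2(0,1)$ associated with the form $\E$ on $V$. Its spectrum consists of eigenvalues $0<\Lambda_1\le\Lambda_2\le\dots$. Since \eqref{E} is a Dirichlet form, $e^{-t\Lambda}$ contracts the uniform norm. It is strongly continuous on $V$ and tends to zero there as $t\to\infty$. By density, both properties also hold on $\mathcal C_0$ with the uniform norm.

\section{Main results}\label{sec:results}

Let $T_s$ be the minimizer of $\E$ subject to $T_s(0)=T_+$ and $T_s(1)=T_-$, and let
\begin{equation}\label{J}
\J(R_+,R_-)=\min\{\E(f):\ f\in H^{3/4},\ f(0)=1,\ f(1)=0\}.
\end{equation}
The following statements hold for all $\gamma>0$, $\lambda_\pm>0$ and $k_\pm\ge0$.

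\begin{theorem}[Stationary state]\label{th1}
Every solution of \eqref{cov} converges, as $t\to\infty$, to the same matrix $C^s_N$, and $C^s_N\simeq T_s$. In particular, $\max_i|\langle p_i^2\rangle-T_s(i/N)|\to0$. The stationary current $J_N=\lambda_+(T_+-\langle p_1^2\rangle)$ satisfies
\[
\lim_{N\to\infty}\sqrt{\gamma N}\,J_N=\J(R_+,R_-)\,(T_+-T_-).
\]
The function $\J$ is non-increasing in each argument, and its extreme values are
\begin{equation}\label{values}
\J(1,1)=\frac{\pi^{3/2}}{8(\sqrt8-1)\zeta(3/2)},\qquad\J(0,0)=\frac{\pi}{4\sqrt2\,\Gamma(3/4)^2}.
\end{equation}
\end{theorem}

The first value is the one predicted in \cite{LMP09}. The second is attained for free ends with $\lambda_\pm=\omega$, the resonant case of \cite{LMP10}.

Given an initial profile $T^0$, we define the solution of the macroscopic equation by
\begin{equation}\label{macro}
T(\cdot,t)=T_s+e^{-t\Lambda}(T^0-T_s).
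\end{equation}

\begin{theorem}[Relaxation]\label{th2}
(a) If $C_N(0)\simeq T^0$, with $T^0(0)=T_+$ and $T^0(1)=T_-$, then
\[
\lim_{N\to\infty}\ \sup_{t\ge0}\ \big|C_N(\tau_Nt)-\diag T(\cdot,t)\big|_\infty=0 .
\]
(b) Assume only that $\tr C_N(0)^2\lesssim N$ and that, for some $T^0\in L^2$, $\frac1{2N}\tr[C_N(0)\diag\varphi]\to\int\varphi T^0$ for all $\varphi\in\mathcal C_0$. Then, for all such $\varphi$,
\[
\lim_{N\to\infty}\ \sup_{t\ge0}\ \Big|\frac1{2N}\tr[C_N(\tau_Nt)\diag\varphi]-\int_0^1\varphi(u)T(u,t)\,\dd u\Big|=0 .
\]
\end{theorem}

The trace in (b) is the mean energy profile tested against $\varphi$. The hypotheses of (b) are those made on the second moments in \cite{KO1,KO2}.

Finally, let $\Delta_N=-\max\operatorname{Re}\operatorname{spec}\Lop$ be the spectral gap of the full covariance dynamics.

\begin{theorem}[Spectrum]\label{th3}
For all BC and all $\ell\ge1$,
\begin{equation}\label{weyl}
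[\pi(\ell-1)]^{3/2}\le\sqrt8\,\Lambda_\ell\le(\pi\ell)^{3/2}.
\end{equation}
If at least one end is free, then $\tau_N\Delta_N\to\Lambda_1$.
\end{theorem}

The limiting operator is compared with earlier proposals in appendix \ref{ap:form}. For fixed ends it is the operator of \cite{LMP10,KBSKD}, for which interlacing bounds similar to \eqref{weyl} were noted in \cite{KBSKD}. For $R_+=R_-$, the stationary problem is the one predicted in \cite{CKMM}, now with a definite prefactor.

For free ends, our boundary terms differ from those stated by Komorowski and Olla. The equation in \cite{KO1} has the same form as ours, but with $(1-2\lambda)/(1+2\lambda)$ in place of $R$; the two coefficients agree only through order $\lambda^2$. The equation in \cite{KO2} has a boundary term proportional to $1-R$, without the factors due to repeated reflections. Our proofs use neither paper. The value \eqref{R} comes from the exact formula \eqref{rho} below, and it is the value compared with simulations in \cite{CKMM}.

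\section{Dynamical equations}\label{sec:dyn}

\subsection{The equivalent network}\label{sec:net}

For a vector $\theta=(\theta_0,\dots,\theta_N)$ and a matrix $Z$, set
\[
\Psi(Z)=\int_0^\infty e^{sA}Ze^{sA\tp}\dd s,\qquad\Phi(\theta)=\Psi\Big(2\sum_{x=0}^N\theta_xb_xb_x\tp\Big).
\]
Both maps preserve positivity. The identity $A+A\tp=-2W$ gives $\Phi(1)=\Pi$, and therefore $\|\Phi(\theta)\|\le|\theta|_\infty$. We define the conductances
\begin{equation}\label{gxy}
g_{xy}=2\int_0^\infty(b_x\cdot e^{sA}b_y)^2\,\dd s .
\end{equation}
They are symmetric because $A\tp=\Theta A\Theta$. They satisfy $b_x\cdot\Phi(\theta)b_x=\sum_yg_{xy}\theta_y$, and in particular $\sum_yg_{xy}=|b_x|^2$. The Laplacian and the energy of this network are
\[
(K_N\theta)_x=\sum_yg_{xy}(\theta_x-\theta_y),\qquad E_N(\theta)=\sum_{x<y}g_{xy}(\theta_x-\theta_y)^2 .
\]
Since $|b_x\cdot b_{x+1}|\ge c$ and $\|A\|\lesssim1$, short times in \eqref{gxy} give
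\begin{equation}\label{nn}
g_{x,x+1}\ge c\qquad(0\le x<N).
\end{equation}
The network is thus connected. Its Dirichlet problem, with data at the two baths, has a unique solution and obeys the maximum principle.

A matrix $C$ is stationary for \eqref{cov} if and only if $C=\Phi(\theta)$ and \eqref{theta} holds. As $|b_x|^2=2\gamma$ on the bonds, this means
\begin{equation}\label{kirch}
C^s_N=\Phi(\theta^s),\qquad K_N\theta^s=0\ \text{ on the bonds},\qquad\theta^s_0=T_+,\quad\theta^s_N=T_- .
\end{equation}
Furthermore, $J_N=|b_0|^2T_+-b_0\cdot C^s_Nb_0=(K_N\theta^s)_0=-(K_N\theta^s)_N$. Hence
\begin{equation}\label{JE}
J_N(T_+-T_-)=E_N(\theta^s).
\end{equation}
For every $N$, the thermal conductance of the chain is therefore the effective conductance of the network.

The same calculation inverts $\Lop$:
\begin{equation}\label{inv}
(-\Lop)^{-1}Z=\Phi(\theta)+\Psi(Z),\qquad(K_N\theta)_x=b_x\cdot\Psi(Z)b_x\ \text{ on the bonds},\qquad\theta_0=\theta_N=0 .
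\end{equation}
By the maximum principle, $(-\Lop)^{-1}$ preserves positivity, and $Y=(-\Lop)^{-1}\Pi$ is positive definite on $\HH$. From $\Lop Y\le-Y/\|Y\|$ we obtain $S_tY\le e^{-t/\|Y\|}Y$. Thus $S_t\to0$, and every solution of \eqref{cov} tends to $C^s_N$.

\subsection{Local equilibrium}

We need to know how fast a local excitation is damped by $e^{tA}$. Let $\delta_\alpha$ be the unit vector along $X_\alpha$. The following lemma is proved in appendix \ref{ap:decay}.

\begin{lemma}\label{decay}
For every coordinate $\alpha$ and every bond $x$,
\[
|e^{tA}\Pi\delta_\alpha|^2\lesssim(1+t)^{-1/2},\qquad|e^{tA}b_x|^2\lesssim(1+t)^{-3/2},
\]
and the same holds with $A\tp$ in place of $A$. If an end is free, then $\|\Psi(\Pi)\|\lesssim N$.
\end{lemma}

We say that vectors $h^N$, defined on the bonds, converge \emph{weakly} to $h$ if $N^{-1}\sum_x\varphi(x/N)h^N_x\to\int\varphi h$ for all $\varphi\in\mathcal C_0$.

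\begin{lemma}\label{le}
(a) If $\theta^N\to f$ with $f$ continuous, then $\Phi(\theta^N)\simeq f$.

(b) If $\|Z_N\|\lesssim1$, the numbers $h^N_x=b_x\cdot\Psi(Z_N)b_x$ are uniformly bounded on the bonds. If $Z_N\simeq h$, they converge weakly to $h$.

(c) If $D_N\simeq f$, then $\limsup_N\sup_{t\ge0}|S_tD_N|_\infty\le\sup|f|$.
\end{lemma}

\begin{proof}
Fix a time $s_0$. Since $A$ is banded and bounded, the exponential series shows that, for $s\le s_0$, the rows and columns of $e^{sA}$ have bounded $\ell^1$ norms and uniformly small tails far from the diagonal. We refer to this property as locality.

(a) The $(\alpha,\beta)$ entry of $\Phi(\theta^N)-f(u_\alpha)\Pi$ is
\[
2\sum_x[\theta^N_x-f(u_\alpha)]\int_0^\infty(\delta_\alpha\cdot e^{sA}b_x)(\delta_\beta\cdot e^{sA}b_x)\,\dd s .
\]
The contribution of $s\le s_0$ tends to zero uniformly, by locality and the continuity of $f$. For the rest we use
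\[
2\sum_x\int_{s_0}^\infty(\delta_\alpha\cdot e^{sA}b_x)^2\dd s=|e^{s_0A\tp}\Pi\delta_\alpha|^2\lesssim s_0^{-1/2}
\]
and the Cauchy--Schwarz inequality. We then let $s_0\to\infty$.

(b) Put $h_x(s)=b_x\cdot e^{sA}Z_Ne^{sA\tp}b_x$. Lemma \ref{decay} gives $|h_x(s)|\lesssim(1+s)^{-3/2}$, which proves boundedness. If $Z_N\simeq h$, locality and dominated convergence give
\begin{equation}\label{dom}
\int_0^\infty\max_{\text{bonds }x}\Big|h_x(s)-h(x/N)\,|e^{sA\tp}b_x|^2\Big|\,\dd s\to0 .
\end{equation}
Since $|e^{sA\tp}b_x|=|e^{sA}b_x|$, it follows that $N^{-1}\sum_x\varphi(x/N)h^N_x=\frac1{2N}\tr\Phi(\varphi h)+o(1)$. Here a function in the argument of $\Phi$ is sampled at the points $x/N$. By (a), the limit is $\int\varphi h$.

(c) Write $D_N=\Phi(f)+Z_N$, so that $Z_N\simeq0$ by (a). By \eqref{contr}, $\|S_t\Phi(f)\|\le\sup|f|$. For the second part, Duhamel's formula reads
\[
S_tZ_N=e^{tA}Z_Ne^{tA\tp}+\frac1\gamma\int_0^tS_{t-s}\Big[\sum_{x=1}^{N-1}h_x(s)b_xb_x\tp\Big]\dd s .
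\]
The last term has norm at most $4\int_0^\infty\max_x|h_x(s)|\,\dd s$, which tends to zero by \eqref{dom}. The entries of the first term tend to zero for $t\le s_0$ by locality, and they are $O(s_0^{-1/2})$ for $t>s_0$ by lemma \ref{decay}.
\end{proof}

\section{Boundary conditions}\label{sec:bc}

\subsection{Exact conductances}

Let $L$ be the negative discrete Laplacian with free ends. Solving $(z-A)X=b_y$ for the momenta, we find that the Laplace transform of $b_x\cdot e^{tA}b_y$ is $\frac z{1+\gamma z}\,b_x\cdot M^{-1}b_y$, where
\[
M=L+\frac{z^2}{1+\gamma z}+\eta_+e_1e_1\tp+\eta_-e_Ne_N\tp,\qquad\eta_\pm=\frac{k_\pm+\lambda_\pm z}{1+\gamma z}.
\]
Take $z=i\Omega$ with $\Omega>0$. Then $z^2/(1+\gamma z)$ is not real, so there is a unique $w$ with
\[
w+w^{-1}-2=\frac{z^2}{1+\gamma z},\qquad|w|<1 .
\]
The sequences $f^\pm_i=w^{-i}+\rho_\pm w^{i-1}$ solve the bulk equations of $Mf=0$. They satisfy the boundary relation $f_0=(1-\eta_\pm)f_1$ when
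\begin{equation}\label{rho}
\rho_\pm=\frac{1-w-\eta_\pm}{1-w+\eta_\pm w}.
\end{equation}
Dividing the product of the left and right solutions by their Wronskian gives
\[
(M^{-1})_{ij}=\frac{f^+_if^-_{N+1-j}}{(1-w^2)\,w^{-N-2}\,(1-\rho_+\rho_-w^{2N})},\qquad i\le j .
\]
Now $b_x\cdot f^+=w^{-x-1}\chi^+_x$ for $x<N$, and similarly, up to a sign, at the right end. Here
\[
\chi^\pm_0=\sqrt{\lambda_\pm}\,(1+\rho_\pm w),\qquad\chi^\pm_x=\sqrt\gamma\,(1-w)(1-\rho_\pm w^{2x})\quad(x\ge1).
\]
Plancherel's formula therefore yields, for $0\le x<y\le N$,
\begin{equation}\label{exact}
g_{xy}=\frac2\pi\int_0^\infty\left|\frac{z}{(1+\gamma z)(1-w^2)}\cdot\frac{w^{y-x}\,\chi^+_x\,\chi^-_{N-y}}{1-\rho_+\rho_-w^{2N}}\right|^2\dd\Omega .
\end{equation}

\subsection{Large chains}

The next two lemmas are derived from \eqref{exact} in appendix \ref{ap:cond}.

\begin{lemma}\label{cond}
Let $0\le x<y\le N$ and $n=y-x$. Let $d\in\{0,1,2\}$ be the number of bonds among $x$ and $y$.

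(a) $g_{xy}\lesssim n^{-d-1/2}$.

(b) There is a constant $n_0$ such that $g_{xy}\ge c\,n^{-5/2}$ whenever $n_0\le n\le\min(x,N-y)$.

(c) For $\nu\otimes\nu$-almost every $u<v$, and $x=\lfloor Nu\rfloor$, $y=\lfloor Nv\rfloor$, one has $\sqrt{\gamma N}\,N^dg_{xy}\to g(u,v)$.
\end{lemma}

\begin{lemma}\label{holder}
For every $\theta$ and all $0\le x,y\le N$, one has $(\theta_x-\theta_y)^2\lesssim|x-y|^{1/2}E_N(\theta)$.
\end{lemma}

With these estimates we can pass to the limit in the Dirichlet problem, by the usual argument of variational convergence.

\begin{lemma}\label{static}
Let $K_N\theta^N=h^N/\tau_N$ on the bonds, with $|h^N|_\infty\lesssim1$ and with boundary values independent of $N$. Then every subsequence of $\theta^N$ has a further subsequence that converges to a function in $H^{3/4}$.

If $h^N$ converges weakly to $h$, then $\theta^N\to f$, where $f$ is the unique minimizer of $\E(f)-2\int hf$ with the given boundary values. In this case $\sqrt{\gamma N}E_N(\theta^N)\to\E(f)$.
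\end{lemma}

\begin{proof}
Put $\E_N=\sqrt{\gamma N}E_N$, and write the sums over bonds as integrals of step functions. All terms are non-negative, so Fatou's lemma and lemma \ref{cond}(c) give
\begin{equation}\label{fatou}
\liminf\E_N(\theta^N)\ge\E(f)\qquad\text{whenever }\theta^N\to f .
\end{equation}
If $\varphi$ is Lipschitz, lemma \ref{cond}(a) bounds the integrands of $\E_N(\varphi)$ by a multiple of $|u-v|^{3/2-d}$. This is integrable for each $d$, and hence
\begin{equation}\label{lip}
\E_N(\varphi)\to\E(\varphi).
\end{equation}

The vector $\theta^N$ minimizes $\E_N(\theta)-\frac2N\sum_xh^N_x\theta_x$. Comparison with the linear profile gives $\E_N(\theta^N)\lesssim1+|\theta^N|_\infty$. On the other hand, lemma \ref{holder} gives $|\theta^N|_\infty\lesssim1+\E_N(\theta^N)^{1/2}$. Thus $\E_N(\theta^N)\lesssim1$, and
\[
|\theta^N_x-\theta^N_y|\lesssim(|x-y|/N)^{1/4}.
\]
The first claim follows from the Arzel\`a--Ascoli theorem and \eqref{fatou}.

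Now let $h^N$ converge weakly, and let $f$ be a limit point. For every Lipschitz $\varphi$ with the given boundary values, minimality, \eqref{fatou} and \eqref{lip} imply, along the subsequence,
\[
\E(f)\le\liminf\E_N(\theta^N)\le\limsup\E_N(\theta^N)\le\E(\varphi)+2\int h(f-\varphi).
\]
By density, this extends to every $\varphi\in H^{3/4}$ with these boundary values. So $f$ is the minimizer, and the choice $\varphi=f$ gives the convergence of the energies.
\end{proof}

\subsection{The stationary state}

\begin{proof}[Proof of theorem \ref{th1}]
Convergence to $C^s_N$ was shown in section \ref{sec:net}. Lemma \ref{static} with $h^N=0$, applied to \eqref{kirch}, gives $\theta^s\to T_s$ and
\[
\sqrt{\gamma N}E_N(\theta^s)\to\E(T_s)=\J\,(T_+-T_-)^2 .
\]
Lemma \ref{le}(a) then gives $C^s_N\simeq T_s$. The limit of the current follows from \eqref{JE} when $T_+\ne T_-$, and $J_N=0$ otherwise. The monotonicity of $\J$ and the values \eqref{values} are derived in appendix \ref{ap:form}.
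\end{proof}

\section{Dynamics of the temperature field}\label{sec:relax}

\subsection{Elimination of the fast variables}

The next lemma takes the place of the adiabatic elimination of \cite{LMP10}. It says that a bounded matrix which evolves slowly is in local equilibrium.

\begin{lemma}\label{slow}
Let $-\tau_N\Lop Y_N=Z_N$, with $\|Y_N\|,\|Z_N\|\lesssim1$. Write $Y_N=\Phi(\theta^N)+\Psi(Z_N)/\tau_N$ as in \eqref{inv}. Then every subsequence has a further subsequence along which $\theta^N\to F$ and $Y_N\simeq F$, for some $F\in V$. If $Z_N\simeq h$ along it, then $\Lambda F=h$.
\end{lemma}

\begin{proof}
Lemmas \ref{le}(b) and \ref{static} give the convergence of $\theta^N$ and the equation for $F$. By lemma \ref{le}(a), it remains to show that $Q=Y_N-\Phi(\theta^N)$ satisfies $Q\simeq0$. This difference is bounded in norm. Since it equals $\Psi(Z_N)/\tau_N$, we have, for every $s_0$,
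\[
Q=e^{s_0A}Qe^{s_0A\tp}+\frac1{\tau_N}\int_0^{s_0}e^{sA}Z_Ne^{sA\tp}\dd s .
\]
Lemma \ref{decay} gives $|Q|_\infty\lesssim s_0^{-1/2}+s_0/\tau_N$, and we choose $s_0=N$.
\end{proof}

\subsection{Convergence at all times}

\begin{proof}[Proof of theorem \ref{th2}(a)]
We subtract $C^s_N$ and use theorem \ref{th1}. It then suffices to prove that
\begin{equation}\label{hom}
D_N\simeq f\in\mathcal C_0\quad\Longrightarrow\quad\sup_{t\ge0}\big|S_{\tau_Nt}D_N-\diag(e^{-t\Lambda}f)\big|_\infty\to0 .
\end{equation}
We follow the pattern of the Trotter--Kato theorem. For $a>0$ let
\[
G_a=a(a-\tau_N\Lop)^{-1}=\int_0^\infty ae^{-at}S_{\tau_Nt}\,\dd t ,
\]
which is a contraction by \eqref{contr}. The matrix $Y_N=G_aD_N$ satisfies $-\tau_N\Lop Y_N=a(D_N-Y_N)$. By lemma \ref{slow}, it has profiles $F$ along subsequences, and each of them solves $\Lambda F=a(f-F)$. Hence
\begin{equation}\label{res}
G_aD_N\simeq f_a:=a(a+\Lambda)^{-1}f .
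\end{equation}

The map $t\mapsto S_{\tau_Nt}Y_N$ is Lipschitz in operator norm, with constant $2a\|D_N\|$. Moreover, $(G_{n/t})^n$ is the average of $S_{\tau_NU}$ over a Gamma variable $U$ of mean $t$ and variance $t^2/n$. Therefore
\[
\|S_{\tau_Nt}Y_N-(G_{n/t})^nY_N\|\le2a\|D_N\|\,t/\sqrt n .
\]
Iterating \eqref{res} gives $(G_{n/t})^nY_N\simeq(1+t\Lambda/n)^{-n}f_a$. As $n\to\infty$, this profile tends to $e^{-t\Lambda}f_a$ in $V$ by the spectral theorem, and hence uniformly. We conclude that $S_{\tau_Nt}Y_N\simeq e^{-t\Lambda}f_a$ for each $t$. The Lipschitz bound makes the convergence uniform on bounded time intervals.

Next, $D_N-Y_N\simeq f-f_a$, and $f_a\to f$ uniformly as $a\to\infty$. Lemma \ref{le}(c) thus gives \eqref{hom} on every interval $[0,t_0]$. Finally, lemma \ref{le}(c) applied to $S_{\tau_Nt_0}D_N$ bounds the limiting error on $[t_0,\infty)$ by $2\sup|e^{-t_0\Lambda}f|$. This tends to zero as $t_0\to\infty$.
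\end{proof}

\begin{proof}[Proof of theorem \ref{th2}(b)]
The adjoint of $S_t$ for the trace pairing is $S^*_tD=\Theta S_t(\Theta D\Theta)\Theta$, so it also satisfies \eqref{hom}. It is enough to consider sequences $t_N\to t\in[0,\infty]$, with the convention $e^{-\infty\Lambda}=0$. Put
\[
Y_N=S^*_{\tau_Nt_N}[\Pi(\diag\varphi)\Pi],\qquad\psi=e^{-t\Lambda}\varphi .
\]
Two applications of \eqref{hom} give $Y_N\simeq\psi$ and $S_{\tau_Nt_N}Y_N\simeq e^{-t\Lambda}\psi$. Hence
\[
\frac1{2N}\tr Y_N^2=\frac1{2N}\tr[(\diag\varphi)\,S_{\tau_Nt_N}Y_N]\to\int\psi^2 .
\]
Expanding the square, we obtain $\tr(Y_N-\diag\psi)^2=o(N)$.

The matrix $D_N=C_N(0)-C^s_N$ has $\tr D_N^2\lesssim N$. By the Cauchy--Schwarz inequality,
\[
\frac1{2N}\tr[(\diag\varphi)\,S_{\tau_Nt_N}D_N]=\frac1{2N}\tr[D_NY_N]=\frac1{2N}\tr[D_N\diag\psi]+o(1).
\]
The right-hand side tends to $\int\psi\,(T^0-T_s)=\int\varphi\,e^{-t\Lambda}(T^0-T_s)$. Adding back $C^s_N$ completes the proof.
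\end{proof}

\subsection{The slowest mode}

\begin{proof}[Proof of theorem \ref{th3}]
The bounds \eqref{weyl} are proved in appendix \ref{ap:form}. For the gap we use the Perron--Frobenius theorem for cones \cite{SV}: if a finite-dimensional semigroup preserves a closed, convex, pointed cone with non-empty interior, then the largest real part of the spectrum of its generator is an eigenvalue, with an eigenvector in the cone. Thus there is $Y_N\ge0$ with $\|Y_N\|=1$ and $\Lop Y_N=-\Delta_NY_N$. Also, $1/\Delta_N$ is the spectral radius of $(-\Lop)^{-1}$.

We first show that $\tau_N\Delta_N\lesssim1$. Let $\phi\ge0$ be the principal Dirichlet eigenvector of $K_N$, with eigenvalue $\epsilon_N$. Inserting a Lipschitz function in the Rayleigh quotient and using \eqref{lip} gives $\epsilon_N\lesssim1/\tau_N$. Keeping only one term of $\Phi(\phi)$, we find
\[
b_x\cdot\Psi(\Phi(\phi))b_x\ge2\phi_x\int_0^\infty s\,(b_x\cdot e^{sA}b_x)^2\dd s\ge c\,\phi_x .
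\]
By \eqref{inv} and the maximum principle, $(-\Lop)^{-1}\Phi(\phi)\ge(c/\epsilon_N)\Phi(\phi)$. Iteration gives $1/\Delta_N\ge c/\epsilon_N$, as required.

Now take a subsequence along which $\tau_N\Delta_N\to a$, and apply lemma \ref{slow} with $Z_N=\tau_N\Delta_NY_N$. We obtain $F\ge0$ with $\Lambda F=aF$. If an end is free, lemma \ref{decay} gives
\[
1=\|Y_N\|\le|\theta^N|_\infty+\Delta_N\|\Psi(\Pi)\|=|\theta^N|_\infty+O(N^{-1/2}),
\]
so $F\ne0$.

Since $\E(|f|)\le\E(f)$, the eigenvalue $\Lambda_1$ has an eigenfunction $F_1\ge0$. Suppose that $a\ne\Lambda_1$. Orthogonality then gives $FF_1\equiv0$, and the bilinear form $\E(F,F_1)$ vanishes. But $FF_1\equiv0$ also implies
\[
\E(F,F_1)=-\iint_{u<v}g(u,v)\,[F(u)F_1(v)+F(v)F_1(u)]\,\dd u\,\dd v<0 .
\]
This contradiction shows that $a=\Lambda_1$.
\end{proof}

\section{Discussion and conclusions}\label{sec:concl}

We have proved the anomalous Fourier law in the stationary state of the harmonic chain with momentum exchange. With the frequency restored, it reads
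\[
J_N=\big[\J(R_+,R_-)+o(1)\big]\,(T_+-T_-)\sqrt{\frac{\omega^3}{\gamma N}} .
\]
The same quadratic form \eqref{E} determines the stationary profile, the approach to it and, when an end is free, the spectral gap.

Formula \eqref{g} has a simple reading. A long wave carries energy over a distance $1/\mu$, and it retains a fraction $R_\pm$ of this energy at each reflection. A fixed end reflects long waves completely, which is why the bath coupling drops out there, as observed in \cite{LMP09,LMP10}. At a free end the limit is invariant under $\lambda\to\omega^2/\lambda$, and the current is largest at $\lambda=\omega$. The boundary layers of \cite{LMP10,DLLMP} are contained in the exact formula \eqref{exact}. They produce no temperature jump in the limit.

Relaxation times of order $N^2$, due to the longest waves, were discussed in \cite{LMP10}. By theorem \ref{th3}, they are absent as soon as one end is free. For two fixed ends we have not determined the gap. However, theorem \ref{th2}(a) shows that such modes leave no trace on individual covariances when the chain starts from local equilibrium.

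Some questions remain open. Our compactness arguments give no rate of convergence in $N$. We have no closed expression for $\J$ between the two values \eqref{values}. Finally, the fluctuations of the energy and of the current involve higher moments, which the network does not describe.

\appendix

\section{Decay of local excitations}\label{ap:decay}

We prove lemma \ref{decay}. Let $X\in\HH$ and $X(t)=e^{tA}X=(r(t),p(t))$.

\emph{Decay of the time derivative.} The energy balance is $\int_0^\infty p\cdot Wp\,\dd t=|X|^2/2$. Since $B\tp B\lesssim W$, it implies $\int|\dot r|^2\dd t\lesssim|X|^2$. From $\ddot p=-B\tp Bp-W\dot p$ we get
\[
\frac{\dd}{\dd t}\Big(p\cdot\dot p+\frac12\,p\cdot Wp\Big)=|\dot p|^2-|\dot r|^2 .
\]
Integration gives
\begin{equation}\label{AX}
\int_0^\infty|AX(t)|^2\dd t\lesssim|X|^2 .
\end{equation}
The vector $AX(t)$ is itself a solution, so its norm does not increase. Hence $\|Ae^{tA}\|\lesssim(1+t)^{-1/2}$. Splitting the time in two halves, we also get $\|A^2e^{tA}\|\lesssim(1+t)^{-1}$.

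\emph{An interpolation inequality.} We claim that
\begin{equation}\label{agmon}
|X|_\infty^2\lesssim|X|\,|AX|=:\delta^2\qquad(X\in\HH).
\end{equation}
Note that $|AX|\lesssim\delta$. The energy balances of $X(t)$ and $AX(t)$ give
\[
p_1(0)^2=-2\int_0^\infty p_1\dot p_1\,\dd t\le\delta^2/\lambda_+ .
\]
As $p_{x+1}-p_x=\dot r_x$, summation gives $p_i^2\le p_1^2+2|p||\dot r|\lesssim\delta^2$ for all $i$.

To bound $r$, introduce the stresses
\[
\sigma_0=\sqrt{k_+}\,r_0+\lambda_+p_1,\qquad\sigma_x=r_x+\gamma\dot r_x\ \text{ on the bonds},\qquad\sigma_N=\sqrt{k_-}\,r_N-\lambda_-p_N .
\]
They satisfy $\dot p_i=\sigma_i-\sigma_{i-1}$ for $1\le i\le N$. Thus consecutive stresses differ by $O(\delta)$, and $|\sigma_x^2-\sigma_y^2|\le2|\sigma||\dot p|\lesssim\delta^2$ for all $x,y$.

Each stress is within $O(\delta)$ of the corresponding elastic force in the list $\sqrt{k_+}r_0,r_1,\dots,r_{N-1},\sqrt{k_-}r_N$. This list contains a zero if an end is free. Otherwise it contains a zero or a change of sign, by \eqref{constraint}. So one stress is $O(\delta)$, and then all stresses and all forces are $O(\delta)$. This proves \eqref{agmon}.

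Applying \eqref{agmon} to $X(t)$ and to $AX(t)$, we obtain
\[
|X(t)|^2_\infty\lesssim(1+t)^{-1/2}|X|^2,\qquad|AX(t)|^2_\infty\lesssim(1+t)^{-3/2}|X|^2 .
\]
On the bonds, $b_x\cdot X(t)=\sqrt\gamma\,\dot r_x(t)$. Duality gives the first two bounds of the lemma for $A\tp$, and conjugation with $\Theta$ gives them for $A$.

\emph{A free end.} Suppose that $k_+=0$, so that $\sigma_0=\lambda_+p_1$. For $1\le n<N$ set $P_n=\sum_{x=1}^nr_x(p_x+p_{x+1})$. Then $|P_n|\lesssim|X(t)|^2$, and
\[
\dot P_n=p_{n+1}^2-p_1^2+\sigma_n\sigma_{n+1}-\sigma_0\sigma_1-\gamma\sum_{x=1}^n\dot r_x(\dot p_x+\dot p_{x+1}).
\]
Using $\sigma_{n+1}=\sigma_n+\dot p_{n+1}$ and $\sigma_1=\sigma_0+\dot p_1$, we deduce
\[
p_{n+1}^2+\tfrac12\sigma_n^2-\dot P_n\lesssim p_1^2+|AX(t)|^2 .
\]
By the energy balance and \eqref{AX}, $\int_0^\infty(p_{n+1}^2+\sigma_n^2)\,\dd t\lesssim|X|^2$. The same bound holds for $p_1$, for $r_n=\sigma_n-\gamma\dot r_n$, and for $\sqrt{k_-}\,r_N=\sigma_{N-1}+\dot p_N+\lambda_-p_N$. Summing over the coordinates gives $\int_0^\infty|X(t)|^2\dd t\lesssim N|X|^2$. After conjugation with $\Theta$, this is $\|\Psi(\Pi)\|\lesssim N$.

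\section{Estimates on the network}\label{ap:cond}

\subsection{Proof of lemma \ref{cond}}

\emph{The factors in \eqref{exact}.} Near $z=0$ we have $w=e^{-\kappa}$, where $2\sinh(\kappa/2)=z(1+\gamma z)^{-1/2}$. The function $\kappa(z)$ is analytic, with real Taylor coefficients, and
\begin{equation}\label{kappa}
\kappa(i\Omega)=i\Omega+\gamma\Omega^2/2+O(\Omega^3).
\end{equation}
By \eqref{rho}, $\rho_\pm$ are also analytic at $0$, with real coefficients. Their value there is $-1$ at a fixed end and $(1-\lambda_\pm)/(1+\lambda_\pm)$ at a free end. Since $|\rho_\pm|^2$ is even in $\Omega$, we have $|\rho_\pm|^2=R_\pm+O(\Omega^2)$. As $\Omega\to0$, the first fraction in \eqref{exact} tends to $1/2$, and $|\chi^\pm_0|^2\to1-R_\pm$.

The denominator in \eqref{rho} does not vanish for $\Omega>0$. If it did, $f_i=w^i$ would be a square-summable solution of $(z^2+B\tp B+zW)f=0$ on a half-line. The scalar product of this equation with $\bar f$ has imaginary part $\Omega\,\bar f\cdot Wf>0$, a contradiction. As $\Omega\to\infty$, we have $|w|\lesssim1/\Omega$, and $\rho_\pm$ have finite limits.

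Put $\Omega_*=\min(\Omega,1)$. By continuity, for all $\Omega>0$,
\[
|w|^2\le e^{-c\Omega_*^2},\qquad|\rho_\pm|^2\le R_\pm+O(\Omega_*^2),
\]
and the first fraction in \eqref{exact} is bounded. Also $|\chi^\pm_x|\lesssim\Omega_*$, except for $x=0$ at a free end, where $|\chi_0^\pm|\lesssim1$. For large $N$, the denominator $|1-\rho_+\rho_-w^{2N}|$ is therefore at least $c\min(1,N\Omega_*^2)$. If an end is free, it is at least $c$, because $R_+R_-<1$. In all cases the integrand of \eqref{exact} is bounded by a multiple of
\begin{equation}\label{major}
(\Omega_*^2+N^{-1})^d\,|w|^{2n}.
\end{equation}

\emph{(a)} The integral of \eqref{major} over $\Omega\le1$ is $\lesssim n^{-d-1/2}$, since $n\le N$. The integral over $\Omega>1$ is $\lesssim e^{-cn}$.

\emph{(b)} Keep only the range $n^{-1/2}\le\Omega\le2n^{-1/2}$. There $|w|^{2n}\ge c$, $|1-w|\ge c\,\Omega$, and the denominator is bounded above. Moreover, $|\rho_+w^{2x}|$ and $|\rho_-w^{2(N-y)}|$ are at most $(1+O(1/n))e^{-c}$, which stays away from $1$ for $n\ge n_0$. The integrand is thus at least $c\,\Omega^4$, and (b) follows.

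\emph{(c)} Put $\mu=\gamma N\Omega^2$, so that $\dd\Omega=\dd\mu/(2\sqrt{\gamma N\mu})$. The range $\Omega>1$ is negligible. On the rest, \eqref{major} bounds the integrand of $\sqrt{\gamma N}N^dg_{xy}$ by a multiple of $(1+\mu)^d\mu^{-1/2}e^{-c\mu(v-u)}$. We may therefore restrict $\mu$ to a compact subset of $(0,\infty)$.

On such a set, \eqref{kappa} gives $w^{2x}=e^{-\mu u}e^{-2i\Omega x}+o(1)$ uniformly, and similarly for the other powers of $w$. For $d=2$ the integrand becomes, up to $o(1)$,
\[
\frac{\mu^{3/2}e^{-\mu(v-u)}}{4\pi}\;
\frac{|1-\rho_+(0)e^{-\mu u}e^{-2i\Omega x}|^2\;|1-\rho_-(0)e^{-\mu(1-v)}e^{-2i\Omega(N-y)}|^2}{|1-\rho_+(0)\rho_-(0)e^{-\mu}e^{-2i\Omega N}|^2}.
\]
We expand the last fraction in a uniformly convergent Fourier series in the three phases. Its terms contain the factors
\[
\exp\Big(2i\sqrt{\mu N/\gamma}\;[\,j_1x/N+j_2(1-y/N)+j\,]\Big),\qquad j_1,j_2\in\{-1,0,1\},\quad j\in\mathbb Z .
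\]
If $0<u<v<1$ and $u+v\ne1$, the bracket has a non-zero limit unless $j_1=j_2=j=0$. By the Riemann--Lebesgue lemma, only the constant term survives the integration over $\mu$. This term is
\[
\frac{(1+R_+e^{-2\mu u})(1+R_-e^{-2\mu(1-v)})}{1-R_+R_-e^{-2\mu}},
\]
which gives \eqref{g}.

If $x=0$, the factor $N|\chi^+_x|^2$ is replaced by $|\chi^+_0|^2\to1-R_+$, and $j_1$ is absent. The case $y=N$ is analogous. This proves (c) for $d=1$ and $d=0$.

\subsection{Proof of lemma \ref{holder}}

Call an interval $I$ of $\ell$ bonds \emph{admissible} if its distance from $\{0,N\}$ is at least $\ell-1$. Subintervals of an admissible interval are admissible. We use lemma \ref{cond}(b) for pairs in $I$ at distance at least $n_0$, and \eqref{nn} for closer pairs. This gives
\[
\sum_{x,y\in I}(\theta_x-\theta_y)^2\lesssim\ell^{5/2}E_N(\theta).
\]
If $I'\subset I$ has at least $\ell/3$ points, the averages of $\theta$ over $I$ and $I'$ therefore differ by $O(\ell^{1/4}E_N^{1/2})$. We halve the interval repeatedly down to a single point and sum the geometric series. The oscillation of $\theta$ on $I$ is then $O(\ell^{1/4}E_N^{1/2})$.

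Two points $1\le x<y\le N/2$ are joined by the admissible intervals with endpoints $x,2x,4x,\dots,y$. The fourth roots of their lengths add up to $O((y-x)^{1/4})$. The right half of the chain is symmetric. The steps to the baths and across the middle are covered by \eqref{nn}, and the triangle inequality completes the proof.

\section{The limiting form}\label{ap:form}

Let $f\in H^1(0,1)$. In \eqref{E} we write $f(v)-f(u)=\int_u^vf'$ and use
\[
\int_{[0,a]}e^{\mu u}m^\pm_\mu(u)\,\nu(\dd u)=e^{\mu a}-R_\pm e^{-\mu a}\qquad(0<a<1).
\]
This gives
\begin{equation}\label{robin}
\E(f)=\frac1{4\pi}\int_0^\infty\frac{\dd\mu}{\sqrt\mu}\int_0^1\!\!\int_0^1\mathcal K_\mu(u,v)f'(u)f'(v)\,\dd u\,\dd v ,
\end{equation}
where $\mathcal K_\mu$ is symmetric and, for $u\le v$,
\[
\mathcal K_\mu(u,v)=\frac{(e^{\mu u}-R_+e^{-\mu u})(e^{\mu(1-v)}-R_-e^{-\mu(1-v)})}{e^\mu-R_+R_-e^{-\mu}} .
\]
For $R_+=R_-$, expanding the denominator and integrating over $\mu$ gives $1/(4\sqrt\pi)$ times the series of images in equation (18) of \cite{CKMM}.

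\emph{Monotonicity.} The kernel $\mathcal K_\mu/(2\mu)$ is the Green function of the quadratic form
\[
\int_0^1(\phi'^2+\mu^2\phi^2)\,\dd u+\mu\,\frac{1+R_+}{1-R_+}\,\phi(0)^2+\mu\,\frac{1+R_-}{1-R_-}\,\phi(1)^2 ,
\]
with a Dirichlet condition at an end where $R_\pm=1$. This form increases with $R_\pm$, so its inverse decreases. Hence $\E(f)$ is non-increasing in $R_\pm$, first for $f\in H^1$ and then, by density, for $f\in H^{3/4}$. The same follows for $\J$.

Subtracting the Dirichlet Green function leaves a kernel of rank two. It gives the boundary terms of \cite{KO1} if the ratio $(1-R)/(1+R)=2\lambda/(1+\lambda^2)$ is replaced by $2\lambda$. This is the difference mentioned in section \ref{sec:results}.

\emph{The two extreme cases.} We use the integral
\[
\frac1{4\pi}\int_0^\infty\frac{2\mu k^2}{\mu^2+k^2}\,\frac{\dd\mu}{\sqrt\mu}=\frac{|k|^{3/2}}{\sqrt8}.
\]
For $R_\pm=1$, we expand $f'$ in sines in \eqref{robin} and obtain
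\begin{equation}\label{E11}
\E(f)=\frac1{\sqrt8}\sum_{n\ge1}(\pi n)^{3/2}f_n^2,\qquad f_n=\sqrt2\int_0^1f(u)\cos(\pi nu)\,\dd u .
\end{equation}
This is the form of the operator of \cite{LMP10}, as written in \cite{KBSKD}. The condition $f(0)-f(1)=1$ reads $\sqrt8\sum_{n\text{ odd}}f_n=1$. The minimum is attained for $f_n\propto n^{-3/2}$ on the odd $n$, so
\[
\J(1,1)^{-1}=8\sqrt8\sum_{n\text{ odd}}(\pi n)^{-3/2}.
\]
This is the first value in \eqref{values}.

For $R_\pm=0$ we have $\mathcal K_\mu=e^{-\mu|u-v|}$, and hence
\begin{equation}\label{E00}
\E(f)=\frac1{4\sqrt\pi}\int_0^1\!\!\int_0^1\frac{f'(u)f'(v)}{|u-v|^{1/2}}\,\dd u\,\dd v .
\end{equation}
The classical identity $\int_0^1|u-v|^{-1/2}[v(1-v)]^{-1/4}\dd v=\sqrt2\,\pi$ holds for $0\le u\le1$. It shows that the minimizer has $f'\propto[u(1-u)]^{-1/4}$, which is the profile found in \cite{CKMM}. The normalization $\int_0^1[u(1-u)]^{-1/4}\dd u=2\Gamma(3/4)^2/\sqrt\pi$ then gives the second value in \eqref{values}.

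\emph{Eigenvalues.} By monotonicity, every $\E$ lies between \eqref{E11} and \eqref{E00}. Without boundary conditions, the form \eqref{E11} has the eigenvalues $(\pi n)^{3/2}/\sqrt8$, $n\ge0$. The min--max principle gives the lower bound in \eqref{weyl}.

For the upper bound, take $f$ of unit $L^2$ norm in the span of $\sin\pi u,\dots,\sin\ell\pi u$, and extend it by zero to the line. Let $\hat f$ be its unitary Fourier transform. By Jensen's inequality, the form \eqref{E00} equals
\[
\frac1{\sqrt8}\int|k|^{3/2}|\hat f|^2\dd k\le\frac1{\sqrt8}\Big(\int k^2|\hat f|^2\dd k\Big)^{3/4}\le\frac{(\pi\ell)^{3/2}}{\sqrt8}.
\]
The min--max principle now gives the upper bound in \eqref{weyl}.

\end{document}
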